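\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp polyhedral approximation and uniformization]{Sharp polyhedral approximation and uniformization of metric surfaces}
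\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every metric surface of locally finite Hausdorff $2$-measure is a Gromov--Hausdorff limit of polyhedral surfaces whose area is asymptotically at most $4/\pi$ times the Hausdorff measure. This constant is optimal and was conjectured by Ntalampekos and Romney. More generally, for an arbitrary metric surface we determine the least limiting area of a polyhedral approximation. It is locally finite exactly when the sums of width times height over disjoint quadrilaterals are locally bounded. The same condition is necessary and sufficient for a monotone Sobolev parametrization, with no assumption on the Hausdorff measure. In each dimension $n\geq3$ we construct a geodesic $n$-sphere of finite Hausdorff $n$-measure that has no approximation of bounded volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
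\tableofcontents

\section{Introduction}

A \emph{metric surface} is a connected topological $2$-manifold, with or without boundary, carrying a metric that induces its topology. Ntalampekos and Romney \cite{NR1,NR2} proved that a metric surface of locally finite Hausdorff $2$-measure is a limit of polyhedral surfaces whose area is asymptotically at most $K$ times the Hausdorff measure, for some absolute constant $K$. They deduced that every such surface has a weakly quasiconformal parametrization. They also showed that $K$ cannot be smaller than $4/\pi$, and conjectured that $4/\pi$ is the optimal value \cite[Sect.~1.1]{NR2}.

In this paper we prove the conjecture. We obtain it from a theorem about all metric surfaces, which identifies the least possible limiting area and says when it is finite. As a result, in both the approximation theorem and the uniformization theorem, the hypothesis on the Hausdorff measure is replaced by a weaker condition that is necessary as well as sufficient. Our surfaces need not be compact, complete or orientable.

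\subsection{Polyhedral approximation}

A \emph{polyhedral approximation} of a metric surface $(X,d)$ consists of polyhedral surfaces $X_n$, metrics $d_n$ on $X_n$ that are locally isometric to the polyhedral metrics, and approximately isometric sequences of topological embeddings $f_n\colon X_n\to X$ and of retractions $R_n\colon X\to f_n(X_n)$. Its \emph{area measures} are
\[
\mu_n(E)=\cH^2(f_n^{-1}(E)),\qquad E\subset X.
\]
This is the notion used in \cite[Thm.~1.1]{NR2}. In the approximations that we construct, $f_n$ is a homeomorphism, so $R_n$ is the identity.

\begin{thm}\label{thm:sharp}
Every metric surface $X$ of locally finite Hausdorff $2$-measure has a polyhedral approximation in which the maps $f_n$ are homeomorphisms and
\[
\limsup_{n\to\infty}\cH^2(f_n^{-1}(A))\leq\frac4\pi\,\cH^2(A)
\]
for every compact set $A\subset X$. If $X$ is a length space, then $d_n$ can be taken to be the polyhedral metric. The constant $4/\pi$ is optimal.
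\end{thm}

To state the general result we introduce two set functions. The first imitates the definition of the length of a curve. For a quadrilateral $Q\subset X$ with sides $\zeta_1,\dots,\zeta_4$ in cyclic order, put $a(Q)=\dist(\zeta_1,\zeta_3)$ and $b(Q)=\dist(\zeta_2,\zeta_4)$. For an open set $U\subset X$ let
\[
\cB(U)=\sup\sum_i a(Q_i)\,b(Q_i),
\]
where the supremum is over finite families of non-overlapping quadrilaterals in $U$. We say that $\cB$ is \emph{locally finite} if every point has a neighborhood $U$ with $\cB(U)<\infty$. This holds when $\cH^2$ is locally finite (Lemma~\ref{lem:basic}), and also for some surfaces of Hausdorff dimension greater than $2$ (Example~\ref{ex:peano}).

The second set function refines the first. A \emph{test map} is a map $\phi\colon X\to\R^2$ given by a finite sum
\[
\phi=\sum_j u_jv_j,\qquad u_j\colon X\to\R\ \text{ $1$-Lipschitz},\qquad v_j\in\R^2,\qquad\sum_j|v_j|\leq2.
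\]
For a Jordan region $D$, let $W(\phi,D)$ be the open set of points of $\R^2\setminus\phi(\partial D)$ about which $\phi|_{\partial D}$ has non-zero winding number. Let
\[
\cA(U)=\sup\sum_i|W(\phi_i,D_i)|,
\]
where the supremum is over finite families of non-overlapping Jordan regions $D_i\subset U$ and test maps $\phi_i$.

\begin{thm}\label{thm:main}
Let $X$ be a metric surface.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{main:lower} For every polyhedral approximation of $X$ and every open set $U\subset X$,
\[
\liminf_{n\to\infty}\mu_n(U)\geq\cA(U)\geq\cB(U).
\]
\item\label{main:upper} Suppose that $\cB$ is locally finite. Then $\cA$ extends to a Radon measure, $\cA(U)\leq\frac4\pi\cH^2(U)$ for every open set $U$, and $X$ has a polyhedral approximation in which the maps $f_n$ are homeomorphisms and $\mu_n\to\cA$ weakly. If $X$ is a length space, then $d_n$ can be taken to be the polyhedral metric.
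\end{enumerate}
In particular, $X$ has a polyhedral approximation with $\limsup_n\mu_n(A)<\infty$ for all compact sets $A$ if and only if $\cB$ is locally finite.
\end{thm}

The proof has two stages. We cut $X$ into small Jordan regions $T$ with rectifiable boundary. In the first stage we cut each $T$ further, along short curves, until the squares of the perimeters of the pieces sum to at most a constant times $\cB(\Int T)$. This gives polyhedral models of $T$ with bounded area, and their conformal parametrizations converge to a Sobolev parametrization of $T$. In the second stage we smooth this parametrization and obtain a polyhedral disk that fills $\partial T$ with almost optimal area. These disks are glued to form $X_n$. We do not use the approximation or uniformization theorems of \cite{NR1,NR2}.

\subsection{Uniformization of metric surfaces}

A \emph{Sobolev parametrization} of $X$ is a proper cell-like map $h\colon Z\to X$ from a Riemannian surface $Z$ that is a uniform limit of homeomorphisms and belongs to $N^{1,2}_{\loc}(Z,X)$. We write $g_h$ for its minimal weak upper gradient. For a measure $\mu$, we write $\Mod_\mu$ for the $2$-modulus with respect to $\mu$, and we omit the subscript when $\mu=\cH^2$.

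\begin{thm}\label{thm:unif}
A metric surface $X$ has a Sobolev parametrization if and only if $\cB$ is locally finite. In this case there is a Sobolev parametrization $h\colon Z\to X$, with $Z$ complete and of constant curvature, such that
\begin{equation}\label{eq:energy}
\int_{h^{-1}(E)}g_h^2\,d\cH^2=\cA(E)
\end{equation}
for every Borel set $E\subset X$, and
\[
\Mod\Gamma\leq\Mod_{\cA}h(\Gamma)\leq\frac4\pi\Mod h(\Gamma)
\]
for every curve family $\Gamma$ in $Z$.
\end{thm}

If $X$ is homeomorphic to $\widehat\C$, to $\cD$ or to $\C$, then $Z$ is conformally equivalent to $\widehat\C$, to $\cD$, or to one of $\D$ and $\C$, respectively. Thus Theorem~\ref{thm:unif} contains \cite[Thms.~1.2 and 1.3]{NR2}.

\subsection{Higher dimensions}

Marti and Soultanis \cite{MS} obtained approximations with controlled volume for linearly locally contractible closed oriented metric $n$-manifolds of finite Hausdorff $n$-measure and finite Nagata dimension. For $n\geq3$, finite Hausdorff measure alone does not suffice, whatever constant is allowed.

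\begin{thm}\label{thm:higher}
For each $n\geq3$ there is a geodesic metric space $X$ homeomorphic to $\mathbb S^n$, with $\cH^n(X)<\infty$, that has the following property. If $X_m$ are Riemannian or polyhedral $n$-manifolds and $f_m\colon X_m\to X$ is an approximately isometric sequence of homeomorphisms, then $\cH^n(X_m)\to\infty$.
\end{thm}

The same space has no metric fundamental class in the sense of Basso, Marti and Wenger \cite{BMW}. Whether finite Hausdorff measure is enough for the existence of such a class is left open in \cite[Sect.~1.1]{MS}.

\subsection{Previous results}

Quasiconformal uniformization of surfaces of locally finite Hausdorff $2$-measure began with Rajala \cite{Raj}. Weakly quasiconformal parametrizations were found in \cite{MW,NR1} for length surfaces and in \cite{NR2} in general; see \cite{MVW} for a variational approach. All of these works assume that $\cH^2$ is locally finite. From \cite{NR1,NR2} we take the plan of decomposing, filling and gluing, the idea of changing the polyhedral metric at large scales, and the method of assembling local parametrizations in Section~\ref{sec:unif}. Cutting a disk along a short curve between opposite sides is used in \cite[Lemma~4.3]{NR2} to reduce perimeters. We combine it with the kind of bookkeeping used in the isoperimetric arguments of Gromov \cite{Gro} and Wenger \cite{Wen}.

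Theorems~\ref{thm:main} and \ref{thm:unif} follow the pattern of the classical theory of Lebesgue area in Euclidean space. There, an area defined from below by degrees equals an area defined from above by polyhedra, and non-degenerate surfaces of finite area have Sobolev parametrizations; see \cite{Ces}. The lower bound $a(Q)b(Q)$ for area is due to Besicovitch \cite{Bes}. Silverman proved it for Lebesgue area \cite{Sil1}, and he extended Morrey's parametrization theorem to surfaces of finite Lebesgue area in metric spaces \cite{Sil2}. So the passage from approximations to parametrizations is not new. What is new, to our knowledge, is the construction of approximations of a metric surface from the finiteness of $\cB$ alone, and with the exact area.

The measure $\cA$ turns out to be the inscribed Riemannian area of a parametrization. Our test maps come from the use of John's theorem in volume estimates by Burago and Ivanov \cite{BI}. Ivanov \cite{Iva} studied the semicontinuity of the inscribed Riemannian volume and its relation to Riemannian fillings, and Lytchak and Wenger \cite[Sect.~10]{LW2} compared Sobolev and Lipschitz fillings. Ikonen, Marti and Vikman \cite{IMV} recently combined such results with uniformization to bound filling areas by the Hausdorff measure of a metric disk. Proposition~\ref{prop:fill} belongs to this circle of ideas. We prove it directly in the form we need.

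\subsection{Outline}

Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:area} we prove the lower bound in Theorem~\ref{thm:main} and compute $\cA$ from a Sobolev parametrization. Section~\ref{sec:decomp} constructs decompositions with rectifiable edges, and Section~\ref{sec:fill} fills their faces. Theorems~\ref{thm:sharp} and \ref{thm:main} are proved in Section~\ref{sec:approx}, and Theorem~\ref{thm:unif} in Section~\ref{sec:unif}. Section~\ref{sec:examples} contains examples and the proof of Theorem~\ref{thm:higher}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Metric surfaces}

The symbols $\partial$ and $\Int$ denote the manifold boundary and interior. We write $\ell$ for length, $N_\delta(E)$ for the open $\delta$-neighborhood of a set $E$, and $|E|$ for the Lebesgue measure of a planar set. The measure $\cH^n$ is normalized to agree with Lebesgue measure on $\R^n$. Weak convergence of measures is tested against compactly supported continuous functions.

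A \emph{Jordan region} is a set homeomorphic to the closed disk $\cD$. A \emph{quadrilateral} is a Jordan region whose boundary is divided into four arcs. Jordan regions are \emph{non-overlapping} if their interiors are disjoint. A \emph{crosscut} of a Jordan region is an arc in it that meets the boundary exactly in its two endpoints.

A \emph{polyhedral surface} $P$ is a surface glued from a locally finite collection of Euclidean triangles by isometries of edges. Its \emph{polyhedral metric} $d_P$ is the resulting length metric. It carries a natural conformal structure. Conformal maps are allowed to reverse orientation.

A map is an \emph{$\eps$-isometry} if it changes distances by at most $\eps$ and every point of the target is within distance $\eps$ of its image. A sequence of $\eps_n$-isometries with $\eps_n\to0$ is \emph{approximately isometric}.

\begin{lemm}\label{lem:inf}
Let $f\colon Y\to X$ be a map of metric spaces with $d(f(x),f(y))\leq d_Y(x,y)+\eps$ for all $x,y\in Y$. For each $1$-Lipschitz function $u$ on $X$ there is a $1$-Lipschitz function $\widetilde u$ on $Y$ with $|\widetilde u-u\circ f|\leq\eps$.
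\end{lemm}

\begin{proof}
Take $\widetilde u(x)=\inf_{y\in Y}\bigl(u(f(y))+d_Y(x,y)\bigr)$.
\end{proof}

A continuous map is \emph{cell-like} if each fiber is a continuum that is contractible in each of its neighborhoods. We use the following facts from \cite{Dav,Sieb}, in the form given in \cite[Thms.~6.2 and 6.3]{NR2}.

\begin{thm}\label{thm:cell}
A uniform limit of homeomorphisms between compact surfaces is cell-like. Conversely, let $h\colon Z\to X$ be a proper cell-like map between metric surfaces that restricts to a proper cell-like map $\partial Z\to\partial X$. Then $h$ is a uniform limit of homeomorphisms.
\end{thm}

\subsection{Seminorms}

For a seminorm $s$ on $\R^2$ with unit ball $B_s$, let
\[
J(s)=\inf\{\sqrt{\det q}: q\text{ is a positive definite quadratic form and }s^2\leq q\}.
\]
This is zero unless $s$ is a norm. If $s$ is a norm, then the infimum is attained at a unique form $q$, the \emph{John form} of $s$. Its unit ball is the ellipse of largest area in $B_s$, it depends continuously on $s$, and $q\leq2s^2$. The function $J$ is monotone and continuous. Moreover,
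\begin{equation}\label{eq:ball}
J(s)\leq\frac4\pi\cdot\frac{\pi}{|B_s|}.
\end{equation}
If the John ellipse is the unit disk, then there are unit vectors $e_i$ with $s(e_i)=1$ and weights $c_i>0$ with $\sum c_i\langle e_i,\cdot\rangle e_i=\mathrm{id}$. See \cite[Thms.~3.1 and 6.2]{Ball}.

\begin{lemm}\label{lem:john}
Let $\xi_1,\dots,\xi_N$ be linear functionals on $\R^2$ and let $s=\max_j|\xi_j|$. Then $J(s)$ is the maximum of $|\det(\sum_j\xi_jv_j)|$ over all $v_j\in\R^2$ with $\sum|v_j|\leq2$.
\end{lemm}

\begin{proof}
Both quantities vanish if $s$ is not a norm, and they transform in the same way under linear changes of variable. So we may assume that the John ellipse is the unit disk. Then $J(s)=1$ and each $\xi_j$ has Euclidean norm at most $1$. The singular values of $\sum\xi_jv_j$ thus have sum at most $2$, and hence product at most $1$. For the converse take $e_i,c_i$ as above. Taking traces gives $\sum c_i=2$. For each $i$ some $\xi_j$ has $|\xi_j(e_i)|=1$, which forces $\xi_j=\pm\langle e_i,\cdot\rangle$. So the identity map has the required form.
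\end{proof}

\subsection{Metric Sobolev spaces}

Let $Z$ be a Riemannian surface and $h\colon Z\to X$ a continuous map. Then $h\in N^{1,2}_{\loc}(Z,X)$ if and only if there is $\rho\in L^2_{\loc}(Z)$ such that, for each $1$-Lipschitz function $u$ on $X$, we have $u\circ h\in W^{1,2}_{\loc}(\Int Z)$ and $|\nabla(u\circ h)|\leq\rho$ a.e. The least such $\rho$ is $g_h$. See \cite[Thm.~7.1.20]{HKST}, and \cite[Lemma~5.6]{NR2} for the extension up to the boundary.

Such a map has at almost every $z$ an approximate metric derivative $\md h_z$, which is a seminorm. It has the following standard properties; see \cite[Thm.~3.5]{AK}, \cite[Sect.~4]{LW1}, \cite[Lemma~3.1]{LW2} and \cite[Sect.~2]{MN}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $u$ is $1$-Lipschitz, then $|D(u\circ h)(z)v|\leq\md h_z(v)$ for a.e.\ $z$ and all $v$. If $\{p_j\}$ is dense in $X$ and $u_j=d(p_j,\cdot)$, then $\md h_z(v)=\sup_j|D(u_j\circ h)(z)v|$ for a.e.\ $z$. Also $g_h(z)=\max_{|v|=1}\md h_z(v)$ a.e.
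\item\label{S2} For every unit speed curve $\gamma$ outside a family of modulus zero, $h\circ\gamma$ is absolutely continuous with speed $\md h(\gamma')$.
\item\label{S3} There is a null set $N\supset\partial Z$ such that, for every Borel set $E\subset X$,
\[
\int_{h^{-1}(E)}\frac{\pi}{|B_{\md h_z}|}\,dz=\int_E\#\bigl(h^{-1}(x)\setminus N\bigr)\,d\cH^2(x).
\]
\end{enumerate}
The density $J(\md h_z)\,dz$ is invariant under bi-Lipschitz changes of coordinates, and $J(\md h)\leq g_h^2$.

\section{The area measure}\label{sec:area}

\subsection{Basic properties}

We often use the stability of winding numbers in the following form. If $K\subset W(\phi,D)$ is compact and a continuous map $\psi\colon D\to\R^2$ is close enough to $\phi$ on $\partial D$, then
\begin{equation}\label{eq:stable}
K\subset W(\psi,D)\subset\psi(D).
\end{equation}
Shrinking each region slightly, we see that $\cA$ and $\cB$ do not change if the regions in their definitions are required to be disjoint and to lie in $\Int X$. Both functions are monotone, and superadditive on disjoint open sets. Their value on $U$ is the supremum of their values on the open sets compactly contained in $U$. If a Jordan region $T\subset X$ is regarded as a metric surface, then its total $\cA$ and $\cB$ equal $\cA(\Int T)$ and $\cB(\Int T)$, since $1$-Lipschitz functions extend from $T$ to $X$.

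\begin{lemm}\label{lem:basic}
For every open set $U$ we have $\cB(U)\leq\cA(U)$ and $\cB(U)\leq\frac4\pi\cH^2(U)$.
\end{lemm}

\begin{proof}
Let $Q$ be a quadrilateral, $a=a(Q)$ and $b=b(Q)$. The test map
\[
\phi=\bigl(\min\{\dist(\cdot,\zeta_1),a\},\ \min\{\dist(\cdot,\zeta_2),b\}\bigr)
\]
sends the sides of $Q$ into the corresponding sides of $[0,a]\times[0,b]$. Hence $|W(\phi,Q)|=ab$, which gives the first inequality. Next, $\phi$ sends a set of diameter $\delta$ into a square of area $\delta^2=\frac4\pi\cdot\frac\pi4\delta^2$. So $ab\leq|\phi(Q)|\leq\frac4\pi\cH^2(Q)$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:lower}]
Take finitely many disjoint Jordan regions $D_i\subset U$, test maps $\phi_i$, and compact sets $K_i\subset W(\phi_i,D_i)$. Suppose that $f_n$ and $R_n$ are $\eps_n$-isometries. Since $R_n$ fixes the $\eps_n$-dense set $f_n(X_n)$, it moves points by at most $3\eps_n$. By Lemma~\ref{lem:inf} there are test maps $\phi_{i,n}$ on $(X_n,d_n)$ within $2\eps_n$ of $\phi_i\circ f_n$. Therefore $\phi_{i,n}\circ f_n^{-1}\circ R_n\to\phi_i$ uniformly.

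Put $E_{i,n}=f_n^{-1}(R_n(D_i))$. For large $n$ these sets are disjoint subsets of $f_n^{-1}(U)$, and $K_i\subset\phi_{i,n}(E_{i,n})$ by \eqref{eq:stable}. On each triangle of $X_n$ we have $|\det D\phi_{i,n}|\leq1$ a.e., by Lemma~\ref{lem:john}. So $\sum|K_i|\leq\sum\cH^2(E_{i,n})\leq\mu_n(U)$. Taking the supremum and using Lemma~\ref{lem:basic} finishes the proof.
\end{proof}

\subsection{The area of a parametrization}

\begin{prop}\label{prop:area}
Let $h\colon Z\to X$ be a Sobolev parametrization. For every open set $U\subset X$ and every Borel set $E\subset X$,
\[
\cA(U)=\int_{h^{-1}(U)}J(\md h)\qquad\text{and}\qquad\int_{h^{-1}(E)}J(\md h)\leq\frac4\pi\cH^2(E).
\]
\end{prop}

\begin{proof}
Let $h_k\colon Z\to X$ be homeomorphisms converging uniformly to $h$.

\emph{Step 1: The upper bound for $\cA(U)$.} Take finitely many disjoint Jordan regions $D_i\subset U\cap\Int X$, test maps $\phi_i$, and compact sets $K_i\subset W(\phi_i,D_i)$. For a fixed large $k$, the disjoint Jordan regions $\Omega_i=h_k^{-1}(D_i)$ lie in $h^{-1}(U)\cap\Int Z$, and $K_i\subset W(\phi_i\circ h,\Omega_i)$ by \eqref{eq:stable}. Approximate $\phi_i\circ h$ near $\Omega_i$ by smooth maps, uniformly and in $W^{1,2}$. By \eqref{eq:stable} their images of $\Omega_i$ eventually cover $K_i$. The area formula, Lemma~\ref{lem:john} and \ref{S1} give
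\[
|K_i|\leq\int_{\Omega_i}|\det D(\phi_i\circ h)|\leq\int_{\Omega_i}J(\md h).
\]
Now sum over $i$ and take the supremum.

\emph{Step 2: The lower bound for $\cA(U)$.} Let $u_j$ be as in \ref{S1}. Put $H=(u_1\circ h,\dots,u_N\circ h)$ and $s_z^N(v)=\|DH(z)v\|_\infty$. Since $J(s^N)$ increases to $J(\md h)$ a.e., it suffices to show that $\int_{h^{-1}(U)}J(s^N)\leq\cA(U)$. We work in disjoint coordinate patches that cover almost all of $Z$.

Almost every $z$ is a Lebesgue point of $J(s^N)$ at which the rescalings $w\mapsto(H(z+rw)-H(z))/r$ converge to $DH(z)$ in $W^{1,2}(\D)$ as $r\to0$; see \cite[Sect.~6.1]{EG}. Along a sequence of scales they then converge in $W^{1,2}$, and so uniformly, on some circle centered at $0$. Suppose also that $z\in h^{-1}(U)$ and $J(s_z^N)>0$. Lemma~\ref{lem:john} gives a test map $\phi=\sum_{j\leq N}u_jv_j$ with $|\det D(\phi\circ h)(z)|=J(s^N_z)$. Fix $\eta>0$. By \eqref{eq:stable}, there are arbitrarily small closed disks $B$ centered at $z$ with
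\[
|W(\phi\circ h,B)|\geq(1-\eta)\int_BJ(s^N).
\]
Vitali's covering theorem gives disjoint disks $B_i\subset h^{-1}(U)$ of this kind, with test maps $\phi_i$, that cover almost all of $h^{-1}(U)\cap\{J(s^N)>0\}$. For any finitely many of them and large $k$, the sets $h_k(B_i)$ are disjoint Jordan regions in $U$. By \eqref{eq:stable},
\[
\liminf_{k\to\infty}|W(\phi_i,h_k(B_i))|\geq|W(\phi_i\circ h,B_i)|.
\]
Hence $\cA(U)\geq(1-\eta)\int_{h^{-1}(U)}J(s^N)$.

\emph{Step 3: The Hausdorff measure.} By \ref{S2}, there is a countable family of coordinate circles with rectifiable images such that any two points of $\Int Z$ are separated by one of them. The fibers of $h$ are connected. So a point of $X$ with two preimages in $\Int Z$ lies on one of countably many rectifiable curves. The multiplicity in \ref{S3} is therefore at most $1$ for $\cH^2$-a.e.\ $x$, and \eqref{eq:ball} gives the last inequality.
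\end{proof}

\section{Decompositions of surfaces}\label{sec:decomp}

\subsection{Crossing curves}

For a quadrilateral $Q$, let $\ell_1(Q)$ be the infimal length of curves in $Q$ from $\zeta_1$ to $\zeta_3$. Define $\ell_2(Q)$ in the same way using $\zeta_2$ and $\zeta_4$. Both numbers are positive, and they may be much larger than $a(Q)$ and $b(Q)$.

\begin{lemm}\label{lem:cross}
We have $\ell_1(Q)\ell_2(Q)\leq\cB(\Int Q)$. In particular, if $\cB(\Int Q)<\infty$, then each pair of opposite sides is joined by a rectifiable arc in $Q$.
\end{lemm}

\begin{proof}
Let $0<a<\ell_1(Q)$ and $0<b<\ell_2(Q)$. For $\delta>0$ and $x\in Q$, let $u(x)$ be the infimum of $\sum d(x_{i-1},x_i)$ over finite chains in $Q$ from $\zeta_1$ to $x$ with steps at most $\delta$. Then $u$ is finite, $u=0$ on $\zeta_1$, and $|u(x)-u(y)|\leq d(x,y)$ whenever $d(x,y)\leq\delta$.

For small $\delta$ we have $u\geq a$ on $\zeta_3$. Otherwise, embed $Q$ isometrically in a Banach space and join the points of chains of length less than $a$ by segments. The Arzel\`a--Ascoli theorem gives, as $\delta\to0$, a curve in $Q$ from $\zeta_1$ to $\zeta_3$ of length at most $a$, a contradiction. Define $v$ in the same way from $\zeta_2$, and fix $\delta$ so small that also $v\geq b$ on $\zeta_4$.

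We need a topological observation. Suppose that a continuous function on a quadrilateral is less than $t$ on one side and greater than $t$ on the opposite side. Then for each $\eta>0$ there is a crosscut between the other two sides on which the function is within $\eta$ of $t$. To see this, identify the quadrilateral with a square, approximate the function by a smooth one, and take a regular level set near $t$. It has an odd number of endpoints on each of the other two sides.

Let $0<2\eta<\sigma<\min\{\delta,a/2,b/2\}$, and let $m,m'$ be the largest integers with $m\sigma<a$ and $m'\sigma<b$. Applying the observation repeatedly, we find successive disjoint crosscuts $\alpha_1,\dots,\alpha_m$ from $\zeta_2$ to $\zeta_4$ with $|u-i\sigma|<\eta$ on $\alpha_i$. In the region between $\alpha_i$ and $\alpha_{i+1}$ we likewise find $m'$ successive disjoint crosscuts from $\alpha_i$ to $\alpha_{i+1}$, with $|v-j\sigma|<\eta$ on the $j$-th one. This produces $(m-1)(m'-1)$ non-overlapping quadrilaterals in $\Int Q$. Between opposite sides of each, $u$ or $v$ changes by more than $\sigma-2\eta$. As $\sigma<\delta$, these sides are at distance at least $\sigma-2\eta$. Therefore
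\[
\cB(\Int Q)\geq(m-1)(m'-1)(\sigma-2\eta)^2.
\]
Letting $\eta\to0$ and then $\sigma\to0$ gives $\cB(\Int Q)\geq ab$.
\end{proof}

\subsection{Decompositions with rectifiable edges}

A \emph{decomposition} of a surface is a locally finite cover by non-overlapping Jordan regions, called \emph{faces}, whose boundaries together form a locally finite graph. Adding a crosscut of a face splits that face in two and gives another decomposition.

\begin{lemm}\label{lem:grid}
Suppose that $\cB$ is locally finite on $X$, and let $\mathcal U$ be an open cover of $X$. There is a decomposition of $X$ such that each face lies in a member of $\mathcal U$, each face either misses $\partial X$ or meets it in exactly one edge, and each edge not contained in $\partial X$ is rectifiable.
\end{lemm}

\begin{proof}
We may assume that $\cB$ is finite on each member of $\mathcal U$. Take a triangulation in which no triangle has two sides on $\partial X$. Take it so fine that each triangle, together with all triangles that meet it, lies in a member of $\mathcal U$. Choose small disjoint closed conical neighborhoods $N_v$ of the vertices $v$.

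If $v\in\Int X$, identify $(N_v,v)$ with $([-3,3]^2,0)$. By Lemma~\ref{lem:cross}, the rectangle $[-2,2]\times[1,2]$ and its three rotations by right angles are each crossed lengthwise by a rectifiable arc. The union of the four arcs separates $v$ from $\partial N_v$, so it contains a rectifiable Jordan curve that surrounds $v$. If $v\in\partial X$, apply Lemma~\ref{lem:cross} to a half-annulus about $v$. Passing to a subarc, we get a rectifiable crosscut of $N_v$ with endpoints in $\partial X$ on either side of $v$. In both cases the curve cuts off a Jordan region $D_v\subset N_v$ that is a neighborhood of $v$.

By the Schoenflies theorem, a homeomorphism of $X$ supported in $\bigcup N_v$ takes a smaller conical neighborhood of each $v$ onto $D_v$. Move the triangulation by this homeomorphism. The regions $D_v$ and the hexagons that remain of the triangles form a decomposition of $X$.

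It remains to treat the edges that separate two hexagons. Enclose them in disjoint thin quadrilaterals, each lying in the union of the two hexagons and having two opposite sides on the curves $\partial D_v$ at the ends of the edge. Lemma~\ref{lem:cross}, applied to a slightly thinner quadrilateral, gives a rectifiable crosscut between these two sides. Replace the edge by this crosscut.
\end{proof}

The next lemma lets us add a curve to a decomposition without creating infinitely many faces.

\begin{lemm}\label{lem:insert}
Let $G$ be a locally finite graph with rectifiable edges in a metric surface. Let $\gamma$ be an arc with endpoints in $G$ and $\ell(\gamma)<\lambda$. Then these endpoints are joined by an arc of length less than $\lambda$ that consists of finitely many arcs in $G$ and finitely many subarcs of $\gamma$, each of which meets $G$ exactly in its endpoints.
\end{lemm}

\begin{proof}
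For an edge $e$, let $\delta_e$ be its length minus the distance between its endpoints. Only finitely many edges meet $\gamma$. After subdividing them, we may assume that their numbers $\delta_e$ sum to less than $\lambda-\ell(\gamma)$. By the triangle inequality, the subarc of $e$ between any $x,y\in e$ has length at most $d(x,y)+\delta_e$.

Choose an edge $e$ containing the initial point of $\gamma$. Replace the part of $\gamma$ up to its last visit to $e$ by the subarc of $e$ with the same endpoints. From there follow $\gamma$, possibly for zero time, until it meets an edge not yet used, and repeat. No used edge is visited again. So the process ends after finitely many steps, and the length grows by at most $\sum\delta_e$. Finally, erase loops.
\end{proof}

\subsection{Squares of perimeters}

\begin{lemm}\label{lem:squares}
Let $T$ be a Jordan region with rectifiable boundary and $\cB(\Int T)<\infty$. Then $T$ has a finite decomposition with faces $T_i$ such that
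\[
\sum_i\ell(\partial T_i)^2\leq401\,\cB(\Int T).
\]
\end{lemm}

\begin{proof}
Call a Jordan region $D\subset T$ of perimeter $L<\infty$ \emph{fat} if $L^2\leq400\,\cB(\Int D)$. Suppose that $D$ is not fat, and divide $\partial D$ into four sides of length $L/4$. By Lemmas~\ref{lem:cross} and \ref{lem:insert}, two opposite sides are joined by an arc $\gamma\subset D$ of length less than $L/20$ that consists of finitely many crosscuts and arcs of $\partial D$. The crosscuts divide $D$ into Jordan regions $D_j$. Their perimeters $L_j$ satisfy $\sum L_j\leq L+2\ell(\gamma)\leq1.1L$.

The endpoints of $\gamma$ divide $\partial D$ into two arcs $\alpha,\beta$, each of length at most $3L/4$. No $\partial D_j$ meets both $\alpha\setminus\gamma$ and $\beta\setminus\gamma$, since otherwise a crosscut of $D_j$ would miss $\gamma$ and separate its endpoints in $D$. Hence $L_j\leq3L/4+\ell(\gamma)\leq0.8L$, and
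\[
\sum_jL_j^2\leq0.88L^2.
\]

Starting with $T$, divide every face that is not fat in this way, and repeat $k$ times. The squared perimeters of the fat faces sum to at most $400\,\cB(\Int T)$, by superadditivity. Those of the other faces sum to at most $0.88^k\ell(\partial T)^2$. Since $\cB(\Int T)>0$, it suffices to take $k$ large.
\end{proof}

\section{Polyhedral fillings}\label{sec:fill}

A \emph{filling} of a Jordan region $T\subset X$ with rectifiable boundary is a polyhedral disk $S$, together with a length-preserving identification of $\partial S$ with $\partial T$, such that $d\leq d_S$ on $\partial T$.

The \emph{box} of perimeter $p$ is the surface of a cube of side $p/4$ with the open top face removed. Its area is less than $p^2$ and its diameter is at most $p$. The distance between two boundary points equals their distance along the boundary. Indeed, a path that avoids the bottom face projects to the boundary without gaining length, and a path that reaches it has length at least $p/2$. So the box of perimeter $\ell(\partial T)$ is a filling of $T$.

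We also use the following \emph{gluing principle}. Let $P$ be glued from a locally finite family of polyhedral disks along boundary arcs, and let $G\subset P$ contain all glued arcs. If a map from $G$ to a metric space is $1$-Lipschitz on $G\cap S$ with respect to $d_S$ for each disk $S$, then it is $1$-Lipschitz with respect to $d_P$. This holds because $d_P$ is an infimum over chains whose consecutive points lie in a common disk.

\subsection{Parametrizing a face}

The following is a classical compactness argument.

\begin{lemm}\label{lem:compact}
Let $P_n$ be polyhedral surfaces, and let $f_n\colon P_n\to X$ be homeomorphisms with $d(f_n(x),f_n(y))\leq d_{P_n}(x,y)+\eps_n$, where $\eps_n\to0$. Let $D\subset X$ be a Jordan region with $M=\sup_n\cH^2(f_n^{-1}(D))<\infty$. Then there are homeomorphisms $\psi_n\colon\cD\to f_n^{-1}(D)$, conformal in $\D$, such that a subsequence of $h_n=f_n\circ\psi_n$ converges uniformly to a Sobolev parametrization $h\colon\cD\to D$. Along this subsequence,
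\begin{equation}\label{eq:lsc}
\int_\D(\chi\circ h)\,g_h^2\leq\liminf_{n\to\infty}\int_{f_n^{-1}(D)}\chi\circ f_n\,d\cH^2
\end{equation}
for every continuous function $\chi\geq0$ on $X$.
\end{lemm}

\begin{proof}
Fix three points of $\partial D$. The Riemann mapping theorem and Carath\'eodory's theorem, applied in $P_n$ or in its double, give $\psi_n$ such that $h_n$ takes $1,i,-1$ to these points. The conformal factor $\rho_n$ of $\psi_n$ satisfies $\int_\D\rho_n^2\leq M$.

Let $\eta>0$ be smaller than the mutual distances of the three points. Since $D$ is homeomorphic to $\cD$, there is $\sigma>0$ such that every crosscut of $D$ and every Jordan curve in $\Int D$ of diameter less than $\sigma$ has a complementary component of diameter less than $\eta$. Let $z\in\cD$ and $0<\delta<1/4$. By the Cauchy--Schwarz inequality in polar coordinates, there is $r\in(\delta,\sqrt\delta)$, $r\neq1-|z|$, such that the image of $\cD\cap\partial B(z,r)$ under $\psi_n$ has length at most $C\sqrt{M/\log(1/\delta)}$. Its image under $h_n$ thus has diameter less than $\sigma$ when $\delta$ is small and $n$ is large, uniformly in $z$. The image of $\cD\setminus\overline B(z,r)$ contains two of the three points. So it is the other component that is small, and $\diam h_n(\cD\cap B(z,\delta))<\eta$.

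The maps $h_n$ are therefore equicontinuous. Pass to a subsequence with $h_n\to h$ uniformly and $\rho_n\to\rho$ weakly in $L^2(\D)$. By Theorem~\ref{thm:cell}, $h$ is cell-like.

Let $u$ be $1$-Lipschitz on $X$, and let $\widetilde u_n$ be the function on $P_n$ given by Lemma~\ref{lem:inf}. The functions $\widetilde u_n\circ\psi_n$ lie in $W^{1,2}(\D)$, have gradient at most $\rho_n$, and converge uniformly to $u\circ h$. Passing to weak limits gives $u\circ h\in W^{1,2}(\D)$ and $|\nabla(u\circ h)|\leq\rho$. So $h$ is a Sobolev map and $g_h\leq\rho$. Finally, $(\chi\circ h_n)^{1/2}\rho_n\to(\chi\circ h)^{1/2}\rho$ weakly in $L^2$, which gives \eqref{eq:lsc}.
\end{proof}

\begin{cor}\label{cor:face}
Let $T$ be a Jordan region with rectifiable boundary and $\cB(\Int T)<\infty$. Then there is a Sobolev parametrization $h\colon\cD\to T$, and
\[
\int_\D J(\md h)=\cA(\Int T)\leq\min\Bigl\{401\,\cB(\Int T),\ \frac4\pi\cH^2(\Int T)\Bigr\}.
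\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:grid}, the surface $T$ has a finite decomposition into faces of diameter less than $1/n$. All edges are rectifiable, since $\partial T$ is. Subdivide each face by Lemma~\ref{lem:squares}, and replace each resulting face by the box of the same perimeter. This gives a polyhedral disk $P_n$ of area at most $401\,\cB(\Int T)$. Let $f_n\colon P_n\to T$ be a homeomorphism that is the identity on the edges and takes each box onto its face. By the gluing principle, $f_n$ is $1$-Lipschitz on the union of the edges. A path between different boxes meets the boundary of both, so $d(f_n(x),f_n(y))\leq d_{P_n}(x,y)+2/n$ for all $x,y$. Lemma~\ref{lem:compact} gives $h$ with $\int_\D g_h^2\leq401\,\cB(\Int T)$. Now apply Proposition~\ref{prop:area} to the surface $T$.
\end{proof}

\subsection{Fillings of almost optimal area}

\begin{prop}\label{prop:fill}
Let $T$ be a Jordan region with rectifiable boundary and $\cB(\Int T)<\infty$, and let $\eta>0$. Then $T$ has a filling $S$ with $\cH^2(S)\leq\cA(\Int T)+\eta$ in which every point is within distance $3\diam T$ of $\partial S$.
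\end{prop}

\begin{proof}
Put $\Delta=\diam T$, $A=\cA(\Int T)$ and $\Sigma=[-1,1]^2$. By a bi-Lipschitz change of variables, we regard the map $h$ of Corollary~\ref{cor:face} as defined on $\Sigma$.

\emph{Step 1: Smoothing.} Let $q_z$ be the John form of the norm $\md h_z+\delta|\cdot|$. The field $q$ is integrable, because $q_z\leq2(g_h(z)+\delta)^2|\cdot|^2$. By dominated convergence we can fix $\delta>0$ such that $\int_\Sigma\sqrt{\det q}<A+\eta/3$. Put $\rho=(\tr q)^{1/2}\in L^2(\Sigma)$, and note that $\md h_z(v)\leq\rho(z)|v|$.

Let $m$ be a large integer and let $t=8/m$. Put
\[
e(t)=\int_{\Sigma\setminus(1-3t)\Sigma}\rho^2,
\]
which tends to $0$ as $m\to\infty$. Embed $T$ isometrically in the Banach space $C(T)$ by $\iota(x)=d(x,\cdot)$. Convolve $q$ and $\iota\circ h$ with the same non-negative mollifier of radius less than $t$. This gives a smooth Riemannian metric $\widetilde q$ on $(1-t)\Sigma$ and a map $u\colon(1-t)\Sigma\to C(T)$. Choose the radius so small that
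\[
\|u-\iota\circ h\|\leq t\qquad\text{and}\qquad\int_{(1-t)\Sigma}\sqrt{\det\widetilde q}<A+\eta/3.
\]
For $p\in T$, the function $z\mapsto u(z)(p)$ is the mollification of $d(h(\cdot),p)$. By \ref{S1} and Jensen's inequality, its derivative in a direction $v$ is at most $\widetilde q(v)^{1/2}$ in absolute value. Also, $u$ takes values in the closed convex hull of $\iota(T)$. So for every curve $\gamma$ from $z$ to $w$,
\begin{equation}\label{eq:u}
\|u(z)-u(w)\|\leq\min\{\ell_{\widetilde q}(\gamma),\Delta\}.
\end{equation}

\emph{Step 2: Points near the boundary.} The integral of $\tr\widetilde q$ over $(1-t)\Sigma\setminus(1-2t)\Sigma$ is at most $e(t)$. Hence there is $r\in(1-2t,1-t)$ with $\int_{\partial(r\Sigma)}\tr\widetilde q\,ds\leq e(t)/t$.

Let $z_1,\dots,z_m$ divide $\partial\Sigma$ into arcs of length $t$. Let $b_j$ be the $\widetilde q$-length of the arc of $\partial(r\Sigma)$ from $rz_j$ to $rz_{j+1}$. Let $a_j$ be the integral of $\rho$ over the segment $I_j$ from $(1-2t)z_j$ to $z_j$. The Cauchy--Schwarz inequality gives $\sum b_j^2\leq e(t)$ and $a_j^2\leq3t\int_{I_j}\rho^2\,ds$. Now slide the points $z_j$ simultaneously along $\partial\Sigma$ through a distance $t$, and average. By Fubini's theorem and \ref{S2}, we can choose their position so that
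\[
\sum_ja_j^2\leq Ce(t)\qquad\text{and}\qquad d(h(rz_j),h(z_j))\leq a_j\quad\text{for all }j,
\]
where $C$ is an absolute constant.

Choose a homeomorphism $\partial\Sigma\to\partial T$ within distance $t$ of $h|_{\partial\Sigma}$, and let $x_j$ be the image of $z_j$. The points $x_j$ divide $\partial T$ into arcs, of lengths $c_j$ say. The diameters of these arcs tend to $0$ uniformly as $m\to\infty$, and hence so do their lengths. Thus $\sum c_j^2\leq\ell(\partial T)\max c_j\to0$. We also have
\begin{equation}\label{eq:rung}
\|u(rz_j)-\iota(x_j)\|\leq a_j+2t.
\end{equation}

\emph{Step 3: The central disk.} On $r\Sigma$ consider the continuous Riemannian metric $\lambda^2\widetilde q$, where
\[
\lambda(z)=\min\bigl\{1,\ \Delta^2/\dist_{\widetilde q}(z,\partial(r\Sigma))^2\bigr\}.
\]
In this metric every point is within distance $\int_0^\infty\min\{1,\Delta^2/s^2\}\,ds=2\Delta$ of the boundary. A curve between boundary points either stays in $\{\lambda=1\}$ or has length at least $\Delta$. So by \eqref{eq:u}, $u$ is still $1$-Lipschitz on $\partial(r\Sigma)$ with respect to the new distance.

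Triangulate $r\Sigma$ by a fine regular grid. Give each triangle the flat metric in which its sides have their $\lambda^2\widetilde q$-lengths. These piecewise constant metrics converge uniformly to $\lambda^2\widetilde q$ as the grid is refined. After scaling by a factor slightly greater than $1$, we obtain a polyhedral metric on $r\Sigma$ that dominates $\lambda^2\widetilde q$ and is as close to it as we wish. Call the resulting disk $S_0$. We may assume that $\cH^2(S_0)\leq A+2\eta/3$, that every point is within distance $5\Delta/2$ of $\partial S_0$, and that the arc from $rz_j$ to $rz_{j+1}$ has length at most $2b_j$. The map $u|_{\partial S_0}$ is $1$-Lipschitz with respect to $d_{S_0}$.

\emph{Step 4: The outer annulus.} Join $rz_j\in\partial S_0$ to $x_j\in\partial T$ by an abstract segment of length $a_j+2t$. Together with the arcs of $\partial S_0$ and $\partial T$, these segments form $m$ loops of lengths
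\[
p_j\leq2b_j+c_j+a_j+a_{j+1}+4t.
\]
Since $mt^2=8t$, Step 2 shows that $\sum p_j^2\to0$ as $m\to\infty$. Glue a box into each loop. The result is a polyhedral disk $S$ whose boundary is identified with $\partial T$ in a length-preserving way. For large $m$, its area is at most $A+\eta$ and every point is within distance $3\Delta$ of $\partial S$.

Map the union of the loops to $C(T)$ by $u$ on $\partial S_0$, by $\iota$ on $\partial T$, and affinely on the segments. By \eqref{eq:rung} this map is $1$-Lipschitz along each loop, and hence on the boundary of each box. It is also $1$-Lipschitz on $\partial S_0$. The gluing principle gives $d\leq d_S$ on $\partial T$.
\end{proof}

\section{Polyhedral approximation}\label{sec:approx}

\begin{prop}\label{prop:approx}
Suppose that $\cB$ is locally finite on $X$, and let $\eps>0$. There are a polyhedral surface $P$, a metric $d'\leq d_P$ locally isometric to $d_P$, and a homeomorphism $f\colon(P,d')\to X$ that is a $20\eps$-isometry, such that
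\begin{equation}\label{eq:approx}
\cH^2(f^{-1}(E))\leq\eps+\min\Bigl\{\cA(U),\ 401\,\cB(U),\ \frac4\pi\cH^2(U)\Bigr\}
\end{equation}
whenever $U$ is open and $N_{2\eps}(E)\subset U$. If $X$ is a length space, we can take $d'=d_P$.
\end{prop}

\begin{proof}
\emph{Step 1: A fine decomposition.} Let $r(x)$ be the minimum of $\eps$ and the supremum of the radii of compact closed balls centered at $x$. This function is positive and $1$-Lipschitz. By Lemma~\ref{lem:grid}, there is a decomposition of $X$ as in that lemma, with faces $T_1,T_2,\dots$, such that $\cB(\Int T_i)<\infty$ and $\diam T_i\leq r(p)/10$ for all $p\in T_i$.

Let $N_i$ be the closed $2\diam(T_i)$-neighborhood of $T_i$. If $N_i$ meets $B(x,r(x)/10)$, then some $p\in T_i$ satisfies $d(p,x)\leq r(p)/5+r(x)/10$. This gives $d(p,x)\leq3r(x)/8$, so $T_i$ meets a compact ball that depends only on $x$. Thus the family $\{N_i\}$ is locally finite.

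\emph{Step 2: A collar.} The boundary of $X$ need not be rectifiable, so we attach a collar to it. Let $X^+=X\cup(\partial X\times[0,1])$, where $(x,0)$ is identified with $x$. Let $\pr\colon X^+\to X$ be the projection and let $t\colon X^+\to[0,1]$ be the height, which vanishes on $X$. Put
\[
d^+(x,y)=d(\pr x,\pr y)+\eps|t(x)-t(y)|.
\]
By the collar neighborhood theorem, $\partial X$ has a collar in $X$ whose fibers have diameter at most $\eps$. Compressing along the fibers gives a homeomorphism $\theta\colon X^+\to X$ with $d(\theta(x),\pr x)\leq\eps$. It is a $3\eps$-isometry.

The sets $\pr^{-1}(T_i)$ are the faces of a decomposition of $X^+$. Let $G_0$ be the union of the edges not contained in $\partial X^+$. All of them are rectifiable. The faces are of two kinds. An \emph{inner} face lies in $X$ and has its boundary in $G_0$. An \emph{outer} face is bounded by an arc of $\partial X^+$ and an arc in $G_0$; the latter consists of an arc in $X$ and two vertical segments of length $\eps$. If $X$ is not a length space, put $G=G_0$ and skip the next step.

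\emph{Step 3: Adding short curves.} Suppose that $X$ is a length space. Choose a finite set $V_i\subset T_i\cap G_0$ such that each point of $T_i\cap G_0$ is joined to $V_i$ by a path in $G_0$ of length at most $2^{-i}\eps$. Join each pair of distinct points $p,q\in V_i$ by an arc in $X$ of length less than
\[
d(p,q)+\min\{2^{-i}\eps,\diam T_i\}.
\]
This arc lies in $N_i$, so all these arcs form a locally finite family.

Treat the arcs one at a time. Apply Lemma~\ref{lem:insert} to the arc and the current graph, keeping the above length bound. Then add to the graph the subarcs that the lemma provides. Each of them is a crosscut of a face and lies in $X$. Such a crosscut splits an inner face into two inner faces. It splits an outer face into an outer face and a Jordan region $T$ that misses $\partial X^+$ and has $\partial T\subset X$. This region lies in $X$, since otherwise it would contain a vertical segment reaching $\partial X^+$. So it is an inner face.

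Each compact set is affected only finitely many times. We thus obtain a decomposition of $X^+$ into inner and outer faces. Let $G$ be the union of its edges not contained in $\partial X^+$, and let $d_G$ be the length metric of $G$. By construction,
\[
d_G(x,y)\leq d(x,y)+5\cdot2^{-i}\eps\qquad\text{for }x,y\in T_i\cap G_0.
\]

Let $\gamma$ be a path in $X$ between points $x,y\in G_0\cap X$. Take a face $T_i$ containing $x$, and move to the last point of $\gamma$ in it. Unless this is the end of $\gamma$, the point lies in another face that $\gamma$ visits later. In particular it lies in $G_0$. Continuing, we find points $x=x_0,x_1,\dots,x_k=y$ of $G_0$, in order along $\gamma$, such that the consecutive pairs lie in distinct faces $T_i$. Hence $d_G(x,y)\leq\ell(\gamma)+5\eps$, and so $d_G(x,y)\leq d(x,y)+5\eps$. Every point of $G$ is within $d_G$-distance $\eps$ of $G_0\cap X$. We conclude that
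\begin{equation}\label{eq:graph}
d_G\leq d^++9\eps\quad\text{on }G.
\end{equation}

\emph{Step 4: Filling the faces.} Choose numbers $\eta_T>0$, one for each face $T$, with sum at most $\eps$. Replace each inner face by the filling from Proposition~\ref{prop:fill} with $\eta=\eta_T$. Replace each outer face, whose boundary arc in $G$ is $\beta$, by a flat rectangle attached to $\beta$ along a side of length $\ell(\beta)$. Take this rectangle to have width at most $\eps$ and area at most $\eta_T$.

We obtain a polyhedral surface $P\supset G$ and a homeomorphism $F\colon P\to X^+$ that is the identity on $G$ and takes each piece onto its face. The gluing principle gives $d^+\leq d_P$ on $G$. For each $x\in P$ there is $\widehat x\in G$ in the same piece with
\begin{equation}\label{eq:hat}
d_P(x,\widehat x)\leq\eps\qquad\text{and}\qquad d^+(F(x),\widehat x)\leq2\eps.
\end{equation}

If $X$ is a length space, let $d'=d_P$, and note that $d_P\leq d_G$ on $G$. Otherwise, let
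\[
d'=\min\{d_P,\ \eps+\kappa\},\qquad\kappa(x,y)=\inf_{a,b\in G}\bigl(d_P(x,a)+d^+(a,b)+d_P(b,y)\bigr).
\]
The function $\kappa$ is $1$-Lipschitz in each variable with respect to $d_P$. It satisfies the triangle inequality, because $d^+\leq d_P$ on $G$. So $d'$ is a metric, and it equals $d_P$ whenever either of the two is less than $\eps$. Also $\kappa=d^+$ on $G$.

In both cases, using \eqref{eq:graph} in the first, we have $d^+\leq d'\leq d^++9\eps$ on $G$. By \eqref{eq:hat}, $F$ is a $15\eps$-isometry. Hence $f=\theta\circ F$ is an $18\eps$-isometry.

Finally, if $f^{-1}(E)$ meets the filling of an inner face $T$, then $T\subset N_{2\eps}(E)\subset U$. Therefore
\[
\cH^2(f^{-1}(E))\leq\eps+\sum_{T\subset U\text{ inner}}\cA(\Int T).
\]
Corollary~\ref{cor:face} and superadditivity give \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:upper}]
Apply Proposition~\ref{prop:approx} with $\eps=1/n$ to obtain a polyhedral approximation by homeomorphisms. By \eqref{eq:approx} and the local finiteness of $\cB$, the measures $\mu_n$ are locally uniformly bounded. Let $\mu$ be the weak limit of a subsequence. Let $U,V$ be open sets such that $\overline V$ is a compact subset of $U$. Along the subsequence, \eqref{eq:approx} and part \ref{main:lower} give
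\begin{gather*}
\mu(V)\leq\liminf_{n\to\infty}\mu_n(V)\leq\min\Bigl\{\cA(U),\frac4\pi\cH^2(U)\Bigr\},\\
\cA(V)\leq\limsup_{n\to\infty}\mu_n(\overline V)\leq\mu(\overline V)\leq\mu(U).
\end{gather*}
Taking the supremum over $V$ yields $\mu(U)=\cA(U)\leq\frac4\pi\cH^2(U)$. So $\cA$ extends to a Radon measure, and every subsequential limit of $\mu_n$ equals it. Hence the whole sequence converges to $\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Lemma~\ref{lem:basic}, $\cB$ is locally finite. For the approximation in Theorem~\ref{thm:main}\ref{main:upper}, a compact set $A$ and an open set $U\supset A$, we have
\[
\limsup_{n\to\infty}\mu_n(A)\leq\cA(A)\leq\frac4\pi\cH^2(U).
\]
The claim follows from the outer regularity of $\cH^2$. Optimality is shown in Example~\ref{ex:norm}.
\end{proof}

\section{Uniformization}\label{sec:unif}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
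If $h$ is a Sobolev parametrization and $U\subset X$ is open and precompact, then Lemma~\ref{lem:basic} and Proposition~\ref{prop:area} give $\cB(U)\leq\int_{h^{-1}(U)}g_h^2<\infty$.

Conversely, suppose that $\cB$ is locally finite. Let $f_n\colon X_n\to X$ be the approximation constructed in the proof of Theorem~\ref{thm:main}\ref{main:upper}. We assemble local limits as in \cite[Sect.~6]{NR2}.

\emph{Step 1: Charts.} Choose countably many Jordan regions $D_k\subset X$ whose topological interiors $V_k$ cover $X$. Apply Lemma~\ref{lem:compact} to each $D_k$ and pass to a diagonal subsequence. We obtain homeomorphisms $h_k^n=f_n\circ\psi_k^n\colon\cD\to D_k$ converging uniformly to Sobolev parametrizations $h_k$. Put
\[
U_k=h_k^{-1}(V_k),\qquad U_{kl}=h_k^{-1}(V_k\cap V_l).
\]
These sets are relatively open in $\cD$.

\emph{Step 2: Transition maps.} On each compact subset of $U_{kl}$, the maps
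\[
\tau_{kl}^n=(h_l^n)^{-1}\circ h_k^n=(\psi_l^n)^{-1}\circ\psi_k^n
\]
are defined for large $n$. They are conformal at points of $\D$. They take points of $\partial\D$ to $\partial\D$, because $V_k\cap\partial D_k\subset\partial X$. So they extend by reflection across $\partial\D$.

Fix $z\in U_{kl}$, and take a disk $B$ with $\overline B\subset\D$ and $h_k(z)\notin h_l(\overline B)$. For large $n$, the extended maps omit $B$ on a fixed neighborhood of $z$. By Montel's theorem and a further diagonal argument, we may assume that $\tau_{kl}^n\to\tau_{kl}$ locally uniformly on $U_{kl}$ for all $k,l$. The limits are locally holomorphic or antiholomorphic up to the boundary.

We have $h_l\circ\tau_{kl}=h_k$, so $\tau_{kl}(U_{kl})\subset U_{lk}$. The identities $\tau_{kk}=\mathrm{id}$ and $\tau_{lm}\circ\tau_{kl}=\tau_{km}$ on $U_{kl}\cap U_{km}$ pass to the limit. Hence $\tau_{kl}\colon U_{kl}\to U_{lk}$ is a conformal diffeomorphism with inverse $\tau_{lk}$.

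\emph{Step 3: The surface $Z$.} Glue the sets $U_k$ by the maps $\tau_{kl}$ to form a space $Z$. The maps $h_k$ define a continuous map $h\colon Z\to X$ with $h^{-1}(V_k)=U_k$. Two points of $Z$ either have different images or lie in a common $U_k$, so $Z$ is Hausdorff. Thus $Z$ is a second countable $2$-manifold with a conformal structure.

The map $h$ is proper and cell-like, since each $h_k\colon U_k\to V_k$ is. The same holds for $h\colon\partial Z\to\partial X$, since $h_k|_{\partial\D}$ is a uniform limit of homeomorphisms of circles. In particular $Z$ is connected, and $h$ is a uniform limit of homeomorphisms by Theorem~\ref{thm:cell}. By the classical uniformization theorem, applied to an orientable double if necessary, $Z$ has a complete conformal metric of constant curvature. With this metric $h$ is a Sobolev parametrization.

\emph{Step 4: Energy and modulus.} Let $\chi\geq0$ be continuous with compact support in some $V_k$. By \eqref{eq:lsc}, the conformal invariance of energy, and the convergence $\mu_n\to\cA$,
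\[
\int_Z(\chi\circ h)\,g_h^2\,d\cH^2\leq\int_X\chi\,d\cA.
\]
So the push-forward of $g_h^2\cH^2$ under $h$ is at most $\cA$. By Proposition~\ref{prop:area}, $\cA$ is the push-forward of $J(\md h)\cH^2$, and $\cA\leq\frac4\pi\cH^2$ on all Borel sets. Since $J(\md h)\leq g_h^2$, we obtain \eqref{eq:energy}.

If $\varrho$ is admissible for $h(\Gamma)$, then by \ref{S2} the function $(\varrho\circ h)g_h$ is admissible for $\Gamma$, up to a family of modulus zero. Therefore
\[
\Mod\Gamma\leq\int_Z(\varrho\circ h)^2g_h^2\,d\cH^2=\int_X\varrho^2\,d\cA\leq\frac4\pi\int_X\varrho^2\,d\cH^2.
\]
Taking infima over $\varrho$ gives both modulus inequalities.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[The constant $4/\pi$]\label{ex:norm}
Let $X$ be the unit square with the $\ell^\infty$ metric, as in \cite[Example~8.2]{NR2}. Then $\cH^2(X)=\pi/4$ and $\cB(X)\geq1$. By Theorem~\ref{thm:main}\ref{main:lower}, the constant in Theorem~\ref{thm:sharp} cannot be lowered, even for length surfaces.

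At the other extreme, suppose that $X$ is a subset of a Hilbert space. Then the metric derivatives of a Sobolev parametrization come from quadratic forms, so the factor $4/\pi$ in \eqref{eq:ball} can be dropped. The proofs give $\cA\leq\cH^2$, and Theorem~\ref{thm:sharp} holds with constant $1$.
\end{example}

\begin{example}[Infinite Hausdorff measure]\label{ex:peano}
There is a continuous surjection $w\colon\cD\to[0,1]^3$ in $W^{1,2}(\D,\R^3)$; see \cite{HT}. Let $X\subset\R^5$ be its graph with the Euclidean metric. Then $X$ is a closed disk that projects onto a cube, so its Hausdorff dimension is at least $3$. On the other hand, $z\mapsto(z,w(z))$ is a Sobolev parametrization, so $\cB(X)<\infty$. Thus Theorems~\ref{thm:main} and \ref{thm:unif} apply to surfaces not covered by \cite{NR2}.
\end{example}

The idea behind Theorem~\ref{thm:higher} is that in dimension $n\geq3$ a branched cover can branch over a set of positive volume. The Hausdorff measure counts this set once, while an approximation must count it with multiplicity. We use the theorem of Oxtoby and Ulam \cite{OU}: any two non-atomic Borel probability measures on $\mathbb S^n$ that are positive on non-empty open sets differ by a homeomorphism.

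\begin{proof}[Proof of Theorem~\ref{thm:higher}]
\emph{Step 1: Branched covers.} For $j\geq1$, let $S_j$ be the round $n$-sphere of volume $2^{-j}$, and put $k=4^j$. Let $w\colon\mathbb S^n\to\mathbb S^n$ be the winding map $(re^{i\vartheta},y)\mapsto(re^{ik\vartheta},y)$. It fixes the great $(n-2)$-sphere $E=\{r=0\}$ and is a $k$-sheeted covering elsewhere.

Let $\sigma_E$ and $\sigma$ be the normalized volumes of $E$ and $\mathbb S^n$. The measure $(1-1/k)\sigma_E+\sigma/k$ has no atoms, because $n\geq3$. So some homeomorphism $\Phi\colon\mathbb S^n\to S_j$ takes it to the normalized volume of $S_j$. The complement of $\Phi(E)$ has volume $2^{-j}/k$. Put $p_j=\Phi\circ w$, and let $Y_j$ be $\mathbb S^n$ with the metric
\[
d(x,y)=\inf\{\ell(p_j\circ\gamma):\gamma\text{ is a path from }x\text{ to }y\}.
\]
Off $E$, the map $p_j$ is a $k$-sheeted local isometry. Every path in $S_j$ lifts under $p_j$ from any preimage of its initial point, and each point of $\Phi(E)$ has a single preimage. Hence $d(x,c)=d_{S_j}(p_j(x),p_j(c))$ for all $x\in Y_j$ and $c\in E$. It follows that $Y_j$ is a length space with the usual topology, that $\diam Y_j\leq2\diam S_j$, and that
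\[
\cH^n(Y_j)\leq k\cdot2^{-j}/k+2^{-j}=2^{1-j}.
\]
The map $p_j\colon Y_j\to S_j$ is $1$-Lipschitz and has degree $\pm4^j$.

\emph{Step 2: A connected sum.} Choose disjoint closed round balls $B_j\subset\mathbb S^n$ converging to a point outside all of them. Choose closed round balls $B_j'\subset Y_j\setminus E$ with $\partial B_j'$ isometric to $\partial B_j$. Take the radii so small that the concentric ball $2B_j'$ is also round. Replace $\Int B_j$ by $Y_j\setminus\Int B_j'$ for every $j$, and give the resulting space $X$ its length metric. The inserted pieces are closed topological balls by the generalized Schoenflies theorem, and their diameters tend to $0$. So $X$ is a geodesic space homeomorphic to $\mathbb S^n$, and $\cH^n(X)\leq\cH^n(\mathbb S^n)+\sum2^{1-j}<\infty$.

Define a map $X\to Y_j$ that is the identity on $Y_j\setminus2B_j'$, stretches the annulus $2B_j'\setminus\Int B_j'$ radially onto $2B_j'$, and sends the rest of $X$ to the center of $B_j'$. Composing with $p_j$ gives a map $q_j\colon X\to S_j$ of degree $\pm4^j$. Its Lipschitz constant is bounded independently of $j$.

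\emph{Step 3: The volume of an approximation.} Fix $j$ and regard $S_j$ as a round sphere in $\R^{n+1}$. Apply Lemma~\ref{lem:inf} to the coordinates of $q_j$ and the map $f_m$, and then project radially onto $S_j$. For large $m$ this gives a $C$-Lipschitz map $X_m\to S_j$ homotopic to $q_j\circ f_m$, where $C$ depends only on $n$. Its degree is $\pm4^j$, so the area formula gives
\[
\cH^n(X_m)\geq C^{-n}4^j\,2^{-j}=C^{-n}2^j.
\]
Since $j$ is arbitrary, $\cH^n(X_m)\to\infty$.
\end{proof}

A metric fundamental class of $X$ is, in particular, an integral $n$-current whose push-forward under each Lipschitz map $X\to\mathbb S^n$ is the degree of the map times the fundamental class of $\mathbb S^n$. The maps $q_j$ show that its mass would be at least a fixed multiple of $2^j$ for every $j$. So $X$ has no such class.

\end{document}
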